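\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ms}{ss}
\begin{document}
\title{\textbf{Disjoint Lagrangians of bounded volume and finiteness of special Lagrangians}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound the number of pairwise disjoint graded Bohr--Sommerfeld Lagrangian submanifolds in terms of their volume, with no assumption on quantum or symplectic cohomology. The bound still holds when the Lagrangians intersect in a narrow range of Maslov indices, and it is proved by counting sheaves over the field with two elements. It follows that a compact Calabi--Yau manifold with rational K\"ahler class contains only finitely many embedded special Lagrangian integral homology spheres in each homology class.
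\end{abstract}

\section{Introduction}

\subsection{Motivations and related works}

How many pairwise disjoint Lagrangian submanifolds of a given kind fit into a symplectic manifold? When their Euler characteristic is non-zero, the intersection form gives a bound. For tori and odd-dimensional spheres it says nothing, and the known general bounds come from special features of closed string invariants. Entov--Polterovich \cite{ep} use semisimplicity of quantum cohomology, and Seidel \cite{ps} uses a dilation in symplectic cohomology. The starting point of this paper is the following result of the same kind.

\begin{theorem}[Li \cite{yl}]
Let $M$ be the completion of a monotone Lefschetz domain, so that in particular $\mathit{SH}^\ast(M)$ is semisimple. Consider closed, monotone, oriented and Spin Lagrangians in $M$ with $m_0\neq0$ and non-zero Floer cohomology, for which a point is a Floer cocycle. At most $\dim\mathit{SH}^0(M)$ of them are pairwise disjoinable.
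\end{theorem}

A compact Calabi--Yau manifold has neither of these features. Nor is there a bound valid for all compact symplectic manifolds: using irrational fluxes, Keating--Smith--Wemyss \cite[Proposition 6.11]{ksw} found a compact six-manifold with infinitely many pairwise disjoint Lagrangian spheres. We therefore ask for a finiteness statement which needs no algebraic hypothesis.

\bigskip

The main reason to want one is the enumeration of special Lagrangians. Joyce \cite{dj} proposed to count the special Lagrangian rational homology spheres $L$ in a fixed homology class, with weight $|H_1(L;\Z)|$. The count is expected to be mirror to a Donaldson--Thomas invariant, see \cite{dj1,mr}. Its definition presupposes the following.

\begin{conjecture}[after Joyce]\label{conjecture:joyce}
A generic compact Calabi--Yau threefold contains only finitely many embedded special Lagrangian rational homology spheres in each homology class.
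\end{conjecture}

These submanifolds are rigid \cite{rm}, and their volume is fixed by the homology class. A sequence of them therefore subconverges as currents. The difficulty is that the limit can be singular and can have multiplicity, and the available regularity theory does not prevent infinitely many smooth special Lagrangians from accumulating on it. Compactness in this weak sense is discussed in \cite{yangli}. Chass\'e \cite{jc} obtains finiteness results for Lagrangians under a bound on the second fundamental form, but special Lagrangians satisfy no such bound a priori. We are not aware of an earlier general finiteness theorem in complex dimension at least three.

\subsection{New results}

Let $(M,\omega)$ be a symplectic manifold of dimension $2n$, with a compatible almost complex structure $J$ and a nowhere vanishing $(n,0)$-form $\Omega$. Volumes refer to the metric $\omega(\cdot,J\cdot)$. We fix a compact subset $\mathcal{K}\subset M$, which may be $M$ itself. We also fix a prequantization, that is, a principal $\R/\Z$-bundle $Y\to M$ with a connection form $\alpha$ such that $d\alpha$ is the pullback of $\omega$. All Lagrangian submanifolds are closed, connected and embedded.

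\begin{definition}
A Lagrangian $L\subset M$ is Bohr--Sommerfeld of level $k$ if the holonomy of the flat bundle $Y|_L$ has order dividing $k$. When $k=1$ we omit the level.
\end{definition}

The form $\Omega$ assigns to $L$ a phase $L\to\R/\pi\Z$. A \textit{grading} is a real lift of the phase, and $L$ is \textit{special} if the phase is constant. Each transverse intersection point of two graded Lagrangians has a Maslov index, recalled in Section \ref{section:grading}.

\begin{definition}
The width $w(L,L')$ of a transverse pair of graded Lagrangians is the difference between the largest and the smallest index of a point of $L\cap L'$. It is $0$ if $L\cap L'=\emptyset$.
\end{definition}

The width does not depend on the choice of gradings. If $L'$ is the pushoff of $L$ by a small Morse function, then $w(L,L')=n$. Our main theorem says that any sufficiently large family of bounded volume contains a pair which is at least this wide.

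\begin{theorem}\label{theorem:main}
There is a constant $C$ with the following property. Let $L_1,\dots,L_r\subset\mathcal{K}$ be graded Bohr--Sommerfeld Lagrangians of volume at most $V$. Suppose that they are pairwise transverse and that $w(L_i,L_j)\leq n-1$ for all $i\neq j$. Then
\begin{equation}
r\leq\exp\big(C(1+V)^2\big).
\end{equation}
\end{theorem}

\begin{corollary}
Let $M$ be a closed symplectic manifold with rational symplectic class, or a Liouville domain. Assume $c_1(M)=0$ and $n\geq2$. Then any collection of $r$ pairwise disjoint Lagrangian spheres in $M$ contains one of volume at least $c\sqrt{\log r}-1$, where $c>0$ does not depend on the collection.
\end{corollary}
\begin{proof}
After rescaling $\omega$ there is a prequantization. A simply connected Lagrangian is Bohr--Sommerfeld and admits a grading.
\end{proof}

Special Lagrangians need not be disjoint, but any finite set of them can be perturbed so that all widths are at most $n-1$. This gives our second result, in which neither the phase nor the diffeomorphism type is fixed.

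\begin{theorem}\label{theorem:special}
For every $k\geq1$ there is a constant $C_k$ such that $\mathcal{K}$ contains at most $\exp(C_k(1+V)^2)$ special Lagrangians which are Bohr--Sommerfeld of level $k$ and have volume at most $V$.
\end{theorem}

By a Calabi--Yau manifold we mean a K\"ahler manifold with a holomorphic volume form. The metric need not be Ricci-flat unless we say so.

\begin{corollary}\label{corollary:compact}
Let $M$ be a compact Calabi--Yau manifold of any dimension with rational K\"ahler class, and let $m\geq1$. Each class in $H_n(M;\Z)$ contains only finitely many embedded special Lagrangians $L$ with $|H_1(L;\Z)|\leq m$. In particular it contains only finitely many special Lagrangian spheres if $n\geq2$, and likewise for integral homology spheres.
\end{corollary}

Thus for projective Calabi--Yau manifolds with their polarizations, Conjecture \ref{conjecture:joyce} holds for each value of Joyce's weight, and no genericity is needed. We do not prove that the weight is bounded in a given class. In the exact case this issue does not arise.

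\begin{corollary}\label{corollary:exact}
Let $M$ be a Ricci-flat Calabi--Yau manifold with exact K\"ahler form, which has an exhausting function that is strictly convex outside a compact set (for example, an asymptotically conical one). Each class in $H_n(M;\Z)$ contains only finitely many embedded special Lagrangians with $b_1=0$.
\end{corollary}

The proof of Theorem \ref{theorem:main} is a pigeonhole argument. We move all the Lagrangians into one ball of a cotangent bundle and attach to each a sheaf of $\mathbb{F}_2$-vector spaces. The Bohr--Sommerfeld condition gives a scale, independent of the Lagrangian, at which this sheaf is non-trivial. At that scale the sheaf is described by its restriction to a fixed grid, hence by a bounded number of matrices whose size is controlled by the volume. Over $\mathbb{F}_2$ there are only finitely many such matrices. Two Lagrangians with the same matrices must have large width. No holomorphic curves are used, and no limit of the Lagrangians is taken.

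Several ingredients have precursors. Embedding in high codimension in order to use sheaves is an idea of Shende and Nadler--Shende \cite{vs,ns}. Sheaves for rational Lagrangians were constructed by Asano--Ike \cite{ai}, following Guillermou \cite{sg}. Approximation by finite data appears in \cite{gv,abc}, and Crofton-type bounds on Floer-theoretic ranks in \cite{cgg}. The perturbation of special Lagrangians is a variant of the uniqueness argument of Thomas--Yau \cite{ty}, developed further in \cite{ijs,yi}.

\subsection{Contents}

Section \ref{section:basic} recalls what we need about gradings and sheaves, and reduces Theorem \ref{theorem:main} to Lagrangians in $T^\ast\R^N$. Section \ref{section:finite} carries out the counting argument. Section \ref{section:app} treats special Lagrangians and discusses the hypotheses.

\section{Basic structures}\label{section:basic}

\subsection{Gradings and indices}\label{section:grading}

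The phase of a Lagrangian plane $\ell\subset T_xM$ is the argument, modulo $\pi$, of the value of $\Omega$ on a real basis of $\ell$. Let $(\ell,\theta)$ and $(\ell',\theta')$ be transverse planes with real lifts of their phases. In suitable unitary coordinates $\ell=\R^n$ and $\ell'=\bigoplus_je^{i\varphi_j}\R$, with $0<\varphi_j<\pi$. Their index is the integer
\begin{equation}\label{eq:index}
\ind(\ell,\ell')=\frac{1}{\pi}\big(\varphi_1+\cdots+\varphi_n+\theta-\theta'\big).
\end{equation}
It satisfies $\ind(\ell,\ell')+\ind(\ell',\ell)=n$. It is constant in continuous families of transverse graded pairs, so it is invariant under the universal cover of the symplectic group \cite{ps1}.

\begin{lemma}\label{lemma:index}
Let $\ell_0,\ell_0'\subset\C^n$ be transverse graded planes of index $\mu$, and let $\ell_1\subset\C^e$ be any graded Lagrangian plane. Every transverse graded pair sufficiently close to $(\ell_0\oplus\ell_1,\ell_0'\oplus\ell_1)$ has index in $[\mu,\mu+e]$.
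\end{lemma}
\begin{proof}
The unordered collection of numbers $e^{2i\varphi_j}$ is defined for every pair of Lagrangian planes, and depends continuously on the pair. So $n$ of the angles are close to those of $(\ell_0,\ell_0')$, and each of the other $e$ is close to $0$ or to $\pi$. Now use (\ref{eq:index}).
\end{proof}

\subsection{Sheaves and Legendrians}\label{section:sheaves}

From now on $\kk=\mathbb{F}_2$. Let $N\geq2$ and $X=\R^N\times\R/\Z$, with coordinates $(x,t)$ and dual coordinates $(\xi,\tau)$. The quotient of $\{\tau>0\}\subset T^\ast X$ by scaling is $T^\ast\R^N\times\R/\Z$, with contact form $dt+p\,dx$, where $p=\xi/\tau$. We write $T_c$ for translation by $c$ in the $t$ direction, acting on points, covectors and sheaves.

Suppose that $p\,dx$ has integer periods on a Lagrangian $L\subset T^\ast\R^N$. Then $L$ has a Legendrian lift $\Lambda$. Since $L$ is embedded,
\begin{equation}\label{eq:chords}
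\Lambda\cap T_c\Lambda\neq\emptyset\iff c\in\Z.
\end{equation}
The image of a Legendrian in $X$ is its \textit{front}.

We use the microlocal theory of \cite{ks}. We consider objects $F$ of the bounded derived category of sheaves of $\kk$-vector spaces on $X$ whose microsupport, away from the zero section, lies in $\{\tau>0\}$. Its projectivization is denoted by $\ms(F)$. For such $F$ there are natural morphisms
\begin{equation}
\sigma_c:F\to T_cF,\qquad c\geq0,
\end{equation}
compatible with composition. When $\ms(F)$ is a Legendrian submanifold, $F$ is \textit{simple} if its microlocal stalks are one-dimensional. The degrees of these stalks form a Maslov potential, so a simple sheaf induces a grading on the Lagrangian projection of each component of $\ms(F)$.

We need three known results. The first is Guillermou's doubling construction.

\begin{proposition}\label{proposition:double}
Let $L\subset T^\ast\R^N$ be a graded Lagrangian on which $p\,dx$ has integer periods, with Legendrian lift $\Lambda$. There is a compactly supported simple sheaf $F$ with
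\begin{equation}
\ms(F)=\Lambda\sqcup T_{1/3}\Lambda.
\end{equation}
It induces the given grading on the first component, and the given grading shifted by $\pm\pi$ on the second.
\end{proposition}
\begin{proof}
The Maslov class of $\Lambda$ vanishes and $\kk^\times$ is trivial. Hence the Kashiwara--Schapira stack of $\Lambda$ has a global simple object \cite[Part 10]{sg}. For small $s>0$, doubling \cite[Part 11]{sg} turns this object into a sheaf $F_s$ supported near the front, with $\ms(F_s)=\Lambda\sqcup T_s\Lambda$. Locally $F_s$ is the fibre of $\sigma_s:F'\to T_sF'$, where $F'$ represents the simple object. The construction is local on $X$; see \cite{ai} for a circle-valued coordinate $t$ and \cite{kl} for an arbitrary base manifold. The local description shows that $F_s$ is simple and that the two gradings differ by $\pm\pi$.

By (\ref{eq:chords}), the links $\Lambda\sqcup T_c\Lambda$ are embedded for $s\leq c\leq1/3$. So they are related by a compactly supported contact isotopy. Its quantization \cite{gks} takes $F_s$ to the required sheaf, up to an overall shift in degree.
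\end{proof}

The second describes morphisms between sheaves in terms of intersection points.

\begin{proposition}\label{proposition:jump}
Let $F,G$ be compactly supported simple sheaves as above. Put $H_c=R\Hom(F,T_cG)$, with the maps $H_c\to H_{c'}$ induced by $\sigma_{c'-c}$ for $c\leq c'$.
\begin{itemize}
\item[(i)] If $\ms(F)\cap T_c\ms(G)=\emptyset$ for all $c\in(c_1,c_2]$, then $H_{c_1}\to H_{c_2}$ is an isomorphism.
\item[(ii)] Suppose that the Lagrangian projections of $\ms(F)$ and $\ms(G)$ are transverse. For any $c$ and small $\delta>0$, the cone of $H_{c-\delta}\to H_c$ is
\begin{equation}
\bigoplus_{z\in\ms(F)\cap T_c\ms(G)}\kk[-d(z)].
\end{equation}
Here $d(z)$ is the index of the corresponding intersection point of the projections, for the gradings induced by $F$ and $G$.
\end{itemize}
\end{proposition}

Part (i) is the microlocal Morse lemma. In (ii) the cone is the complex of sections of $\mu\mathit{hom}(F,T_cG)$ over $\{\tau>0\}$. See \cite[Section 4]{ik} and \cite[Section 4]{ai}, or the Sato--Sabloff triangle of \cite{kl}. The comparison of degrees with Maslov indices is Asano's Appendix C to \cite{ik}. In the local model $F=\kk_{\{t\geq f\}}$, $G=\kk_{\{t\geq g\}}$, the degree $d(z)$ is the Morse index of $g-f$. The opposite sign convention for indices would replace each index by $N$ minus itself, which has no effect on widths.

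The third is the microlocal cut-off lemma. Let $E$ be a finite-dimensional real vector space and $\gamma\subset E$ a proper closed convex cone with non-empty interior. Let $E_\gamma$ be the set $E$ with the topology consisting of the open sets $U$ such that $U+\gamma=U$. Let $\phi:E\to E_\gamma$ be the identity map.

\begin{proposition}[{\cite[Propositions 3.5.3 and 5.2.3]{ks}, \cite[Section 1]{ks1}}]\label{proposition:cutoff}
Let $F$ be a bounded complex of sheaves on $E$. Suppose that every covector in its microsupport is non-positive on $\gamma$. Then $\phi^{-1}R\phi_\ast F\to F$ is an isomorphism, and so is $R\Gamma(U+\gamma;F)\to R\Gamma(U;F)$ for every convex open set $U$.
\end{proposition}

\subsection{Stabilization}

We now transfer the problem to a cotangent bundle. The essential point is that the transfer uses no bound on the curvature of the Lagrangians.

\begin{proposition}\label{proposition:stab}
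There are $N\geq2$ and constants $\rho,C_0$, depending only on $(M,\omega,J,\Omega,Y,\alpha,\mathcal{K})$, with the following property. For any $L_1,\dots,L_r$ as in Theorem \ref{theorem:main}, there are pairwise transverse graded Lagrangians
\[
\widetilde{L}_1,\dots,\widetilde{L}_r\subset\{|x|\leq\rho,\ |p|\leq\rho\}\subset T^\ast\R^N
\]
on which $p\,dx$ has integer periods, such that $\Vol(\widetilde{L}_i)\leq C_0(1+V)$ and $w(\widetilde{L}_i,\widetilde{L}_j)\leq N-1$ for $i\neq j$.
\end{proposition}
\begin{proof}
We may replace $M$ by a relatively compact open neighbourhood of $\mathcal{K}$.

\medskip\noindent\textit{Step 1: an exact manifold with trivial tangent bundle.}
Let $P\to M$ be the fibre product of $Y$ with the bundle of unitary frames on which $\Omega$ is real and positive. This is a principal bundle for the connected group $\R/\Z\times SU(n)$, whose Lie algebra we denote by $\mathfrak{g}$. Choose a connection form $A$ on $P$. On $P\times\mathfrak{g}^\ast$, with $\eta$ the coordinate on $\mathfrak{g}^\ast$, put
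\begin{equation}
\lambda=\alpha+\langle\eta,A\rangle.
\end{equation}
Along $P\times\{0\}$ we have $d\lambda=\omega+\langle d\eta\wedge A\rangle$. There the tangent space is the symplectic direct sum of $\ker A$ and $\mathfrak{g}\oplus\mathfrak{g}^\ast$, and the tautological frame identifies $\ker A$ with $\C^n$. Let $\widehat{M}$ be the product of $P$ with a small ball in $\mathfrak{g}^\ast$. Then $(\widehat{M},d\lambda)$ is symplectic, and the identifications above extend to a symplectic trivialization of $T\widehat{M}$.

\medskip\noindent\textit{Step 2: an embedding.}
Choose a smooth embedding $x:\widehat{M}\to\R^N$. There are functions $p_j$ with $\lambda=\sum p_j\,dx_j$, and $(x,p)$ is a symplectic embedding in $T^\ast\R^N$ which pulls back $p\,dx$ to $\lambda$. Its symplectic normal bundle is stably trivial. After increasing $N$, we may assume that it is trivial of complex rank $3s$ with $s\geq1$.

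A framing of the normal bundle, together with the trivialization of $T\widehat{M}$, differs from the constant framing of $T^\ast\R^N$ by a map $\widehat{M}\to Sp(2N,\R)$. Multiplying one normal vector by a suitable function $\widehat{M}\to U(1)$, we make this map trivial on fundamental groups. It then lifts to the universal cover of $Sp(2N,\R)$, so gradings and indices can be computed in either framing.

Shrink $\widehat{M}$ slightly, keeping $P|_\mathcal{K}\times\{0\}$ inside it. The symplectic neighbourhood theorem gives a ball $B\subset\C^{3s}$ and a symplectic embedding $\widehat{M}\times B\to T^\ast\R^N$ which induces the chosen normal framing. The pullback of $p\,dx$ differs from the sum of $\lambda$ and the standard primitive on $B$ by a closed form which vanishes on $\widehat{M}\times\{0\}$. This form is therefore exact.

\medskip\noindent\textit{Step 3: closing up in the normal direction.}
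Ekholm--Eliashberg--Murphy--Smith \cite{eems} constructed an embedded Lagrangian $S^1\times S^2\subset\C^3$ with vanishing Maslov class. Its group of periods is cyclic. Rescaling it and taking a product of $s$ copies, we get a graded Lagrangian $K\subset B$ with periods in $\frac{1}{q}\Z$, for some integer $q\geq1$.

For a graded Bohr--Sommerfeld Lagrangian $L\subset\mathcal{K}$, put
\begin{equation}
L^+=P|_L\times\{0\}\times K\subset\widehat{M}\times B\subset T^\ast\R^N.
\end{equation}
This is a closed, connected, embedded Lagrangian contained in a fixed compact set. Its volume is at most a constant times $\Vol(L)$. The restriction of $\lambda$ to $P|_L\times\{0\}$ is $\alpha$, which has integer periods by the Bohr--Sommerfeld condition. So the periods of $p\,dx$ on $L^+$ lie in $\frac1q\Z$.

Consider a point of $L^+$ given by a frame $f$ at $y\in L$ and a point $z\in K$. In the product framing, the tangent plane there is
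\begin{equation}\label{eq:plane}
f^{-1}(T_yL)\oplus\mathfrak{g}\oplus T_zK.
\end{equation}
Since $\Omega$ is positive on $f$, the first summand has the same phase as $T_yL$. Hence the gradings of $L$ and $K$ give a grading of $L^+$.

\medskip\noindent\textit{Step 4: perturbation.}
Every point of $L_i^+\cap L_j^+$ lies over some $y\in L_i\cap L_j$. By (\ref{eq:plane}), the two tangent planes there have the form in Lemma \ref{lemma:index}, with $e=N-n$ and $\mu$ the index of $y$. Make the $L_i^+$ pairwise transverse by sufficiently small Hamiltonian isotopies. By compactness and Lemma \ref{lemma:index}, the resulting widths are at most
\[
(n-1)+(N-n)=N-1.
\]
Finally, apply the map $(x,p)\mapsto(x,qp)$. It makes the periods integral and preserves indices.
\end{proof}

\section{Finiteness}\label{section:finite}

Fix $N$ and $\rho$ as in Proposition \ref{proposition:stab}. Call a sheaf \textit{admissible} if it is obtained from Proposition \ref{proposition:double} for a Lagrangian in $\{|x|\leq\rho,\ |p|\leq\rho\}$. An admissible sheaf is locally constant away from its front and has compact support. So it vanishes on the connected set $\{|x|>\rho\}$.

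\subsection{Persistence modules}

Let $E=\R^N\times\R$ be the universal cover of $X$, and let $\one=(0,1)\in E$ generate the deck group $\Z$. We identify sheaves on $X$ with $\Z$-equivariant sheaves on $E$.

Choose a basis $e_0,\dots,e_N$ of $E$ with $\sum e_i=\one$, so close to the vertical direction that $(p\,dx+dt)(e_i)>0$ whenever $|p|\leq\rho$. Write $y\leq y'$ if $y'-y$ has non-negative coordinates in this basis. Put
\[
\gamma=\{y\leq0\},\qquad U_y=y+\mathrm{Int}(\gamma).
\]
Proposition \ref{proposition:cutoff} applies to all admissible sheaves and to their translates.

Let $\mathcal{P}$ be the abelian category of $\Z$-equivariant presheaves of $\kk$-vector spaces on the partially ordered set $(E,\leq)$. Sections over the sets $U_y$ define a derived functor
\begin{equation}
\Phi:D^+(X)\to D^+(\mathcal{P}),\qquad\Phi_F(y)=R\Gamma(U_y;F).
\end{equation}
For $v\in E$, let $T_v$ denote translation by $v$, so that $T_c=T_{c\one}$. It acts on $\mathcal{P}$ by $(T_v\Psi)(y)=\Psi(y-v)$, and it commutes with $\Phi$. For $v\geq0$, restriction gives a natural transformation $\sigma_v:\Psi\to T_v\Psi$. When $v=c\one$ and $\Psi=\Phi_F$, this is the image of the morphism $\sigma_c$ of Section \ref{section:sheaves}.

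\begin{lemma}\label{lemma:persistence}
The functor $\Phi$ is fully faithful on shifts and translates of admissible sheaves. If $F$ is admissible, then:
\begin{itemize}
\item[(i)] $\Phi_F(y)$ is isomorphic to the stalk $F_y$ whenever $y$ does not lie over the front;
\item[(ii)] $\sigma_c:F\to T_cF$ is non-zero for $0\leq c<1/3$;
\item[(iii)] $\sigma_c:F\to T_cF$ is zero for all sufficiently large $c$.
\end{itemize}
\end{lemma}
\begin{proof}
The sets $U_y$ form a basis of the topology of $E_\gamma$. So $\Phi$ has an exact left adjoint, namely sheafification on $E_\gamma$ followed by $\phi^{-1}$. The counit at $F$ is $\phi^{-1}R\phi_\ast F\to F$. Whether it is an isomorphism can be checked after forgetting the $\Z$-action, so Proposition \ref{proposition:cutoff} gives full faithfulness.

For (i), take a small open box $U$ with upper corner $y$, contained in a neighbourhood of $y$ on which $F$ is constant. Then $U+\gamma=U_y$, and Proposition \ref{proposition:cutoff} gives $\Phi_F(y)\cong R\Gamma(U;F)\cong F_y$.

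For (ii), note that by (\ref{eq:chords}) the set $\ms(F)$ meets $T_c\ms(F)$ only when $c\in\frac13\Z$. By Proposition \ref{proposition:jump}(i), the map $\Hom(F,F)\to\Hom(F,T_cF)$ is an isomorphism for $0\leq c<1/3$. It sends the identity to $\sigma_c$, and $F\neq0$.

For (iii), choose $v\in\R^N\times\{0\}$ with $|v|>2\rho$, and $c$ so large that $-c\one\leq v\leq c\one$. By full faithfulness, $\sigma_{2c}$ factors as
\[
F\to T_{c\one+v}F\to T_{2c}F.
\]
The first two sheaves have disjoint supports, so the first arrow is zero.
\end{proof}

\subsection{Restriction to a grid}

Set $\varepsilon=1/7$, so that $2\varepsilon<1/3$. For $y_0\in E$ consider the grid
\begin{equation}
\Gamma=y_0+\varepsilon(\Z e_0+\cdots+\Z e_N),
\end{equation}
which is invariant under the deck group. An equivariant presheaf on $(\Gamma,\leq)$ is the same thing as a $\Gamma/\Z$-graded module over the polynomial ring
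\[
S=\kk[s_0,\dots,s_N],
\]
where $s_i$ acts as restriction from $y$ to $y-\varepsilon e_i$. Restricting $\Phi_F$ to $\Gamma$ gives an object $A_F$ of the derived category of such modules. If $\Gamma$ misses the front, Lemma \ref{lemma:persistence}(i) gives
\begin{equation}\label{eq:stalks}
H^\ast(A_F)\cong\bigoplus_{y\in\Gamma/\Z}H^\ast(F_y).
\end{equation}

We have no control on the cohomological degrees in (\ref{eq:stalks}), so we use a relation weaker than isomorphism. Say that $A$ is \textit{similar} to $A'$ if there are morphisms $a_j:A\to A'[j]$ and $b_j:A'[j]\to A$, for finitely many $j\in\Z$, with $\sum_jb_ja_j=\mathrm{id}_A$.

\begin{lemma}\label{lemma:interleave}
Let $F,G$ be admissible, and suppose that $A_F$ is similar to $A_G$. Then for some $j\in\Z$,
\[
\Hom(F,T_\varepsilon G[j])\neq0\quad\text{and}\quad\Hom(G,T_\varepsilon F[-j])\neq0.
\]
\end{lemma}
\begin{proof}
Let $f(y)$ be the largest point of $\Gamma$ below $y\in E$. The map $f$ is monotone and equivariant, and $y-\varepsilon\one\leq f(y)\leq y$. Pullback by $f$ is exact, and restriction gives morphisms
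\[
\Phi_F\xrightarrow{\ \iota_F\ }f^\ast A_F\xrightarrow{\ \kappa_F\ }T_\varepsilon\Phi_F.
\]
Both $\kappa_F\iota_F$ and $T_\varepsilon(\iota_F)\kappa_F$ are the natural transformation $\sigma_\varepsilon$. The same holds for $G$. Omitting shifts from the notation, put
\[
u_j=\kappa_G\circ f^\ast a_j\circ\iota_F,\qquad v_j=\kappa_F\circ f^\ast b_j\circ\iota_G.
\]
By naturality of $\sigma_\varepsilon$,
\begin{align*}
\sum_jT_\varepsilon(v_j)\circ u_j&=\sum_jT_\varepsilon(\kappa_F)\circ T_\varepsilon(f^\ast b_j)\circ\sigma_\varepsilon\circ f^\ast a_j\circ\iota_F\\
&=T_\varepsilon(\kappa_F)\circ\sigma_\varepsilon\circ f^\ast\Big(\sum_jb_ja_j\Big)\circ\iota_F=\sigma_{2\varepsilon}.
\end{align*}
This is non-zero by Lemma \ref{lemma:persistence}(ii). So for some $j$ both $u_j$ and $v_j$ are non-zero. By full faithfulness they are morphisms of sheaves.
\end{proof}

The next lemma is where the finiteness of $\kk$ is used.

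\begin{lemma}\label{lemma:count}
Fix a set $\Sigma\subset\Gamma/\Z$ with $m\geq1$ elements, and an integer $D$. Consider complexes of graded $S$-modules whose total cohomology has dimension at most $D$ and has its $\Gamma/\Z$-degrees in $\Sigma$. In any collection of more than
\begin{equation}\label{eq:count}
(D+1)\,m^D\,2^{2^{N+1}D^2}
\end{equation}
such complexes, there are two which are similar.
\end{lemma}
\begin{proof}
Let $Q$ be the free associative $\kk$-algebra on generators $s_I$, indexed by the non-empty subsets $I\subset\{0,\dots,N\}$. Give $s_I$ cohomological degree $1-|I|$ and internal degree $-\varepsilon\sum_{i\in I}e_i$. Define
\[
ds_I=\sum s_{I'}s_{I''},
\]
where the sum is over ordered decompositions of $I$ into two non-empty subsets. This is the cobar construction of the Koszul dual coalgebra of $S$. The map $Q\to S$ sending $s_{\{i\}}$ to $s_i$ and the other generators to zero is a quasi-isomorphism. It therefore identifies the derived categories of graded modules.

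By homotopy transfer, every complex $A$ is isomorphic in this category to its cohomology $H$, equipped with the zero differential and a suitable $Q$-module structure; see \cite{lv} for these standard facts. Choose a basis of $H$ which is homogeneous for both gradings. Record its size, the $\Gamma/\Z$-degrees of its elements, and the matrices of the operators $s_I$. We do not record the cohomological degrees. The number of possible records is at most (\ref{eq:count}).

Suppose that $H$ and $H'$ have the same record. The linear isomorphism $a:H\to H'$ which matches the bases preserves $\Gamma/\Z$-degrees and commutes with every $s_I$. Let $a_j$ be its component of cohomological degree $j$, and $b_j$ the component of $a^{-1}$ of degree $-j$. Since the $s_I$ are homogeneous, all these components commute with them. They are therefore morphisms of $Q$-modules; there are no signs in characteristic two. Taking the degree zero part of $a^{-1}a=\mathrm{id}$ gives $\sum_jb_ja_j=\mathrm{id}$.
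\end{proof}

\subsection{Ranks and volume}

\begin{lemma}\label{lemma:volume}
There is a constant $C_1$, depending only on $N$ and $\rho$, such that for the admissible sheaf $F$ of a Lagrangian $L$,
\begin{equation}
\int_X\dim H^\ast(F_y)\,dy\leq C_1\Vol(L).
\end{equation}
\end{lemma}
\begin{proof}
On a Legendrian lift of $L$ we have $|dt|\leq\rho|dx|$. So the volume of $\ms(F)$ is at most a constant times $\Vol(L)$. Let
\[
\varpi:\ms(F)\to\R^{N-1}\times\R/\Z,\qquad\varpi(x,p,t)=(x_2,\dots,x_N,t).
\]
This is a $1$-Lipschitz map between $N$-manifolds. By the area formula,
\begin{equation}\label{eq:area}
\int\#\varpi^{-1}(z)\,dz\leq\Vol(\ms(F)).
\end{equation}

Let $l_z\subset X$ be the line in the $x_1$ direction over $z$. If $z$ is a regular value of $\varpi$, then $l_z$ meets the front only on immersed sheets, and transversely. Two immersed sheets through one point are transverse to each other, because $\ms(F)$ is embedded and lies in $\{\tau>0\}$. Their intersections thus have dimension $N-1$, and almost every $l_z$ avoids them.

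Along such a line, $F$ vanishes for $x_1<-\rho$ and is locally constant away from the front. At each crossing the stalks on the two sides differ by a one-dimensional cone, since $F$ is simple. Hence $\dim H^\ast(F_y)\leq\#\varpi^{-1}(z)$ for all $y\in l_z$ off the front. Integrate over $|x_1|\leq\rho$ and use (\ref{eq:area}).
\end{proof}

\subsection{Proof of Theorem \ref{theorem:main}}

Let $\widetilde{L}_1,\dots,\widetilde{L}_r$ be given by Proposition \ref{proposition:stab}, and let $F_1,\dots,F_r$ be their admissible sheaves.

\medskip\noindent\textit{Choosing the grid.}
Let $y_0$ range over a fundamental box of the lattice $\varepsilon\bigoplus_i\Z e_i$. For almost every $y_0$, the grid $\Gamma$ misses all $r$ fronts. By (\ref{eq:stalks}), the integral of $\dim H^\ast(A_{F_i})$ over $y_0$ equals the integral in Lemma \ref{lemma:volume}. So we can choose $y_0$ such that $\Gamma$ misses the fronts and
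\[
\sum_{i=1}^r\dim H^\ast(A_{F_i})\leq rC_2(1+V),
\]
where $C_2$ does not depend on the Lagrangians. At least half of the $A_{F_i}$ then have total cohomology of dimension at most $D=\lceil2C_2(1+V)\rceil$. Their $\Gamma/\Z$-degrees lie in $\{|x|\leq\rho\}$, and the number $m$ of points of $\Gamma/\Z$ in this region is bounded independently of $y_0$.

Twice the number (\ref{eq:count}) is at most $\exp(C(1+V)^2)$ for a suitable $C$. Suppose that $r$ is larger than this. By Lemmas \ref{lemma:count} and \ref{lemma:interleave}, there are two different members $\widetilde{L},\widetilde{L}'$ of the collection, with sheaves $F,G$, and an integer $j$, such that
\begin{equation}\label{eq:nonzero}
H^jR\Hom(F,T_\varepsilon G)\neq0,\qquad H^{-j}R\Hom(G,T_\varepsilon F)\neq0.
\end{equation}

\medskip\noindent\textit{Producing intersection points.}
Put $H_c=R\Hom(F,T_cG)$ and take a non-zero class in $H^j(H_\varepsilon)$. By Lemma \ref{lemma:persistence}(iii), its image in $H^j(H_c)$ vanishes for large $c$. Since $\widetilde{L}\cap\widetilde{L}'$ is finite, Proposition \ref{proposition:jump}(i) shows that there is a first $c>\varepsilon$ at which this happens.

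The cone of $H_{c-\delta}\to H_c$ then has non-zero cohomology in degree $j-1$. By Proposition \ref{proposition:jump}(ii), there is a point $z\in\widetilde{L}\cap\widetilde{L}'$ with
\begin{equation}\label{eq:first}
j-1=\ind(z)+e.
\end{equation}
Here $\ind(z)$ is the index for the ordered pair $(\widetilde{L},\widetilde{L}')$. The correction $e$ records which components of $\ms(F)$ and $\ms(G)$ meet.

Apply the same argument to the second group in (\ref{eq:nonzero}). Reversing the order of a pair replaces its index by $N$ minus that index. So there is a point $z'\in\widetilde{L}\cap\widetilde{L}'$ with
\begin{equation}\label{eq:second}
-j-1=N-\big(\ind(z')+e'\big),
\end{equation}
where $e'$ is the correction for a possibly different pair of components.

By Proposition \ref{proposition:double}, changing the component of $\ms(F)$ changes the correction by one, and so does changing the component of $\ms(G)$. Hence $|e-e'|\leq2$. Adding (\ref{eq:first}) and (\ref{eq:second}) gives
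\begin{equation}
\ind(z')-\ind(z)=N+2+e-e'\geq N.
\end{equation}
This contradicts $w(\widetilde{L},\widetilde{L}')\leq N-1$.\qed

\section{Applications}\label{section:app}

\subsection{Special Lagrangians}

Let $L\subset M$ be special, with phase $\theta$. Choose a Weinstein neighbourhood whose fibres are tangent to $J(TL)$ along $L$. For a small function $h$ on $L$, the phase of the graph of $dh$ over $x\in L$ has the form $\Theta(x,dh,\nabla^2h)$, where $\Theta$ is smooth and $\Theta(x,0,0)=\theta$. Its linearization $\mathcal{L}$ at $h=0$ is a second order operator with no zeroth order term. Up to sign, its principal part is the Laplacian.

\begin{lemma}\label{lemma:continuation}
If $L$ and $L'$ are distinct special Lagrangians, then $L\cap L'$ is nowhere dense in $L$.
\end{lemma}
\begin{proof}
Let $O$ be the interior of $L\cap L'$ in $L$, and suppose that it is not empty. Then the two phases agree modulo $\pi$. At a point $x$ in the closure of $O$, the two submanifolds are tangent. So near $x$, $L'$ is the graph of $dh$ for a function $h$ satisfying
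\[
\Theta(\cdot,dh,\nabla^2h)-\Theta(\cdot,0,0)=0.
\]
On a small ball around $x$, we can regard this as a linear elliptic equation for $h$ with smooth coefficients and no zeroth order term. The function $h$ is constant on a non-empty open subset of the ball. By unique continuation \cite{na} it is constant on the whole ball. Thus $O$ is closed. Since $L$ and $L'$ are closed and connected, $L=L'$.
\end{proof}

\begin{lemma}\label{lemma:perturb}
Let $L_1,\dots,L_r$ be distinct special Lagrangians. After arbitrarily $C^\infty$-small Hamiltonian isotopies, they are pairwise transverse and all widths are at most $n-1$.
\end{lemma}
\begin{proof}
Grade $L_i$ by a constant $\theta_i\in[0,\pi)$. By Lemma \ref{lemma:continuation},
\[
Z_i=L_i\cap\bigcup_{j\neq i}L_j
\]
is a proper closed subset of $L_i$. Choose a Morse function $f_i$ on $L_i$ with no critical point in $Z_i$. For large $\kappa$, the term of order $\kappa^2$ dominates $\mathcal{L}(e^{\kappa f_i})$ on $Z_i$. So for a suitable sign, $h_i=\pm e^{\kappa f_i}$ satisfies $\mathcal{L}h_i>0$ on $Z_i$.

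For small $s>0$, replace $L_i$ by the graph of $s^i\,dh_i$. Its phase is
\[
\theta_i'=\theta_i+s^i\mathcal{L}h_i+O(s^{2i}).
\]
Fix $i<j$. The intersection points of the perturbed Lagrangians lie close to $L_i\cap L_j$. If $\theta_i=\theta_j$, then at these points
\[
\theta_i'-\theta_j'=s^i\mathcal{L}h_i+O(s^{i+1})\in(0,\pi).
\]
If $\theta_i\neq\theta_j$, then $\theta_i'-\theta_j'$ is close to the non-zero constant $\theta_i-\theta_j\in(-\pi,\pi)$.

In either case $\theta_i'-\theta_j'$ lies in $(0,\pi)$ at every intersection point, or lies in $(-\pi,0)$ at every intersection point. These conditions are open, so they survive a further small perturbation which achieves transversality. By (\ref{eq:index}), the indices then all lie in $\{1,\dots,n\}$ or all lie in $\{0,\dots,n-1\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:special}]
Replace $\omega$ by $k\omega$ and $Y$ by $Y/\Z_k$. This rescales volumes by a constant and reduces us to the case $k=1$. Given finitely many special Lagrangians as in the statement, perturb them using Lemma \ref{lemma:perturb}. Hamiltonian isotopies preserve the Bohr--Sommerfeld condition. The perturbed Lagrangians lie in a fixed compact neighbourhood of $\mathcal{K}$ and have volume at most $V+1$. Now apply Theorem \ref{theorem:main}.
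\end{proof}

\subsection{Homology spheres}

\begin{proof}[Proof of Corollary \ref{corollary:compact}]
Rescale $\omega$ so that it has a prequantization. If $|H_1(L;\Z)|\leq m$, then $L$ is Bohr--Sommerfeld of level $m!$. If $L$ is special of phase $\theta$, then for one of its orientations $e^{-i\theta}\Omega|_L$ is a positive multiple of the volume form. The multiple is bounded below by a constant $c>0$ depending only on $M$. Hence
\begin{equation}\label{eq:calibration}
\Vol(L)\leq c^{-1}\Big|\int_L\Omega\Big|.
\end{equation}
Since $\Omega$ is closed, the right hand side depends only on the homology class of $L$. Apply Theorem \ref{theorem:special} with $\mathcal{K}=M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:exact}]
Let $\lambda$ be a primitive of $\omega$, and take $Y=M\times\R/\Z$ with $\alpha=dt+\lambda$. A Lagrangian with $b_1=0$ is exact, hence Bohr--Sommerfeld. With $\Omega$ the parallel volume form, special Lagrangians are minimal. By the maximum principle, all the closed ones lie in one compact sublevel set $\mathcal{K}$ of the exhausting function. Conclude by (\ref{eq:calibration}) and Theorem \ref{theorem:special}.
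\end{proof}

\subsection{Remark on the general case}

Neither the Bohr--Sommerfeld condition nor the volume bound can be dropped from Theorem \ref{theorem:special}. A flat two-torus contains continuous families of parallel closed geodesics, and it contains Bohr--Sommerfeld geodesics of every rational slope. Embeddedness cannot be dropped from Theorem \ref{theorem:main}, since a ball contains infinitely many disjoint Whitney spheres of bounded volume.

Theorem \ref{theorem:special} also applies to special Lagrangians which are not rigid. For instance, a special Lagrangian fibration of a compact polarized Calabi--Yau manifold has only finitely many smooth Bohr--Sommerfeld fibres at each level, however its singular fibres behave.

Two cases of Conjecture \ref{conjecture:joyce} are not covered by our argument: irrational K\"ahler classes, and sequences in one homology class along which the order of the holonomy tends to infinity. In both, the chord gap (\ref{eq:chords}) is lost, so there is no common scale at which to compare the sheaves. We also prove nothing about how Joyce's count behaves under deformations of $M$.

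\end{document}
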